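\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{flushleft}
{\huge\bf A Lov\'asz Local Lemma for Matroid Bases}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The \emph{Lov\'asz Local Lemma (LLL)} replaces a union bound over all bad events by a local condition. It relies on independence, which is lost when the object to be chosen has to be a spanning tree of a given graph or a base of a given matroid. The effect is visible in the \emph{crossing base problem}. Here we are given a fractional base $x$ and $m$ sets of $x$-weight at most $1$, with every element in at most $d$ sets, and we want a base that has few elements in each set. For partition matroids the LLL gives the bound $O(\log d/\log\log d)$. For general matroids, the known bounds are $O(\log m/\log\log m)$, due to Chekuri, Vondr\'ak and Zenklusen [FOCS'10], and $d$, due to Kir\'aly, Lau and Singh [Combinatorica'12].

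We close this exponential gap. Every matroid has a base that achieves $O(\log d/\log\log d)$, which is optimal, and such a base can be found deterministically in polynomial time.

The bound follows from our main result, an LLL for the bases of an arbitrary matroid. Its criterion differs from the standard one for partition matroids by a factor of $2$, and it writes $x$ exactly as an average of bases that avoid all bad events. The proof adapts the idea behind the sharp threshold for the distributed LLL by Brandt, Maus and Uitto [PODC'19]: fix the variables under a bookkeeping invariant, and derive the existence of a good step from the curvature of the invariant.
\end{abstract}

\section{Introduction}
A common way to construct a combinatorial object is to round a fractional solution at random and to argue that none of a list of bad events occurs. If the argument is a union bound, the guarantee deteriorates with the length of the list. The Lov\'asz Local Lemma~\cite{EL75} removes this dependence, provided that each event is independent of most others.

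This proviso fails when the object has to satisfy a global constraint. In a random spanning tree of a general graph, for instance, edges are correlated at arbitrarily large distances. Negative correlation is enough to recover Chernoff bounds~\cite{AGM17,CVZ10}, and with them the union bound. It does not supply a sparse dependency graph.

\paragraph{The LLL over a Matroid.}
Let $M$ be a matroid on a set $E$ of $n$ elements, and let $P$ be the convex hull of the indicator vectors $\one_B$ of its bases. A point $x\in P$ is a \emph{fractional base}. We are given a family $\F$ of nonempty subsets of $E$, and the bad events are ``$A\subseteq B$'' for $A\in\F$. A base is \emph{good} if it contains no member of $\F$. Every increasing event that fails on the empty set is a union of such events. For $z\in\R^E$ we write $z(S)=\sum_{v\in S}z_v$ and $z^S=\prod_{v\in S}z_v$. In algorithmic statements, all numbers are rational, $M$ is given by an independence oracle, and $\F$ is given as a list.

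\paragraph{Frequency vs.\ Violation.}
The standard test case is the \emph{crossing} (or \emph{degree-bounded}) \emph{base problem}, studied for spanning trees by Bil\`o, Goyal, Ravi and Singh~\cite{BGRS04}. We are given $x\in P$ and sets $S_1,\dots,S_m$ with $x(S_i)\le b_i$, and every element lies in at most $d$ of the sets. The task is to find a base $B$ for which each $|B\cap S_i|$ is not much larger than $b_i$.

Take $b_i=1$. If $M$ is a partition matroid that picks one element from each part, the choices are independent and the LLL gives $O(\log d/\log\log d)$~\cite{LLRS01,Sri06,HS19}. For general matroids, iterated rounding gives $d$~\cite{KLS12} (see also~\cite{BKN09} for trees), and dependent rounding gives $O(\log m/\log\log m)$~\cite{CVZ10}. To our knowledge, no bound that depends only on $d$ and grows more slowly than every power of $d$ was known, even for spanning trees.

\paragraph{Our Contributions.}
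We prove an LLL for all matroids and use it to determine the correct dependence on $d$. We introduce the method in the case where the bad sets are the edges of a graph.

\begin{theorem}\label{thm:pairs}
Let $x\in P$ and let $G$ be a graph on $E$ in which every neighborhood $N(v)$ satisfies $x(N(v))<1/16$. Then some base contains no edge of $G$.
\end{theorem}

Existence results of this kind for graphs are known, with better constants, from the topological method of Aharoni and Berger~\cite{AB06}. We include Theorem~\ref{thm:pairs} because its proof, which uses only linear algebra, extends to bad sets of any size.

\paragraph{Beyond Two Elements per Event.}
For the crossing base problem we have to forbid large sets and profit from their small probability. This leads to the following question.
\begin{quote}\itshape
Does the local criterion that guarantees a good base in a partition matroid also do so, up to constant factors, in every matroid?
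\end{quote}
Our main theorem gives a positive answer.

\begin{theorem}\label{thm:main}
Let $x\in P$ and suppose that $z\in\R_{\ge0}^E$ satisfies
\begin{equation}\label{eq:crit}
x_v+\sum_{A\in\F:\,v\in A}z^A\ \le\ \frac{z_v}{2}\qquad\text{for all }v\in E.
\end{equation}
Then there is a distribution on good bases $B$ with $\Pr[v\in B]=x_v$ for all $v\in E$ and $\Pr[S\subseteq B]\le z^S$ for all $S\subseteq E$.

Suppose further that we are given $x$ and $z$ satisfying \eqref{eq:crit} with right-hand side $(1/2-\gamma)z_v$, where $\gamma>0$. Then for costs $c\ge0$ and $\delta>0$, a good base with $c(B)\le(1+\delta)\,c\cdot x$ can be found deterministically in time polynomial in the input length, $1/\gamma$ and $1/\delta$.
\end{theorem}

For comparison, the criterion of Harris and Srinivasan~\cite{HS19} for partition matroids is \eqref{eq:crit} with $z_v$ in place of $z_v/2$, summed over each part. Choosing $z=4x$ shows that the condition
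\begin{equation}\label{eq:simple}
\sum_{A\in\F:\,v\in A}(4x)^{A\setminus\{v\}}\le\frac14\qquad\text{for all }v\in E
\end{equation}
is sufficient. For the crossing base problem we obtain the following.

\begin{corollary}\label{cor:main}
Let $x\in P$ and $c\in\R^E$. Let $S_1,\dots,S_m\subseteq E$ satisfy $x(S_i)\le b_i$, where $b_i\ge1$, and let every element lie in at most $d$ of these sets, where $d\ge 3$. Each of the following bounds is achieved for all $i$ by some base $B$ with $c(B)\le c\cdot x$:
\begin{enumerate}
\item[(a)] $\displaystyle |B\cap S_i|=O\Big(b_i+\frac{\log d}{\log(2+(\log d)/b_i)}\Big)$;
\item[(b)] $|B\cap S_i|\le(1+\eps)b_i+O(\eps^{-1}\log(d/\eps))$, for any given $\eps\in(0,1)$.
\end{enumerate}
For $c\ge0$, bases with these bounds and cost at most $(1+\delta)\,c\cdot x$ can be found deterministically in time polynomial in the input length, $1/\delta$ and, in (b), $1/\eps$.
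\end{corollary}

A standard example shows that both \eqref{eq:simple} and (a) are tight. Take a path with $k$ edges and replace every edge by $q$ parallel copies. Put $x\equiv1/q$, and let the sets $S_i$ be all $q^k$ spanning trees. Then $b_i=k/q$ and $d=q^{k-1}$, and every base has $k$ elements in some $S_i$. For $q=k$ this gives $b_i=1$ and $k=\Theta(\log d/\log\log d)$. If the $S_i$ are the bad sets, there is no good base, although $\sum_{A\ni v}(x/2)^{A\setminus\{v\}}=2^{1-k}$. So at most the constant factor in front of $x$ in \eqref{eq:simple} can be improved.

\paragraph{Applications.}
In the \emph{minimum crossing spanning tree} problem one minimizes $\max_i|B\cap S_i|$ over the spanning trees $B$ of a graph. Solving the natural linear program and applying Corollary~\ref{cor:main} gives a deterministic $O(\log d/\log\log d)$-approximation. By the example above, this matches the integrality gap. The same holds for every matroid.

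The theorem also allows local sparsification without losing connectivity. Let $G$ be a simple, $\Delta$-regular, $\Delta$-edge-connected graph, and let $j\ge1$ and $g\ge3$ satisfy $8(12j)^{g-1}\le\Delta$. Then $G$ has $j$ edge-disjoint spanning trees whose union has no cycle of length at most $g$. Indeed, by the theorem of Nash-Williams and Tutte, $G$ has $\lfloor\Delta/2\rfloor$ edge-disjoint spanning trees. A random choice of $j$ of them gives a fractional base $x\le3j/\Delta$ of the $j$-fold union of the graphic matroid. An edge lies in at most $\Delta^{\ell-2}$ cycles of length $\ell$, so the sum in \eqref{eq:simple} is at most $\sum_{\ell=3}^g(12j)^{\ell-1}/\Delta\le1/4$.

\paragraph{Techniques and Generalization.}
Our starting point is the method of Brandt, Maus and Uitto~\cite{BMU19}. They fix random variables one at a time and store auxiliary values that certify that no event has become too likely. These values may be rearranged in every step. A good step always exists because the vectors that the auxiliary values can \emph{represent} form a set with convex complement.

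In a matroid there are no independent variables, and which elements can be traded against each other changes during the process. We therefore attach the bookkeeping to the elements. Each undecided element $v$ has a value $t_v$, which must exceed $x_v$ by more than a \emph{charge} $C_v(t)$ that measures the danger at $v$. In place of convexity in all directions, we show that the constraints curve the right way on a subspace of dimension at least $\sum_vt_v$. The matroid removes at most $\sum_vx_v$ dimensions. Since $t_v>x_v$, a good direction remains. The number of bad events never enters this count.

The factor $2$ in \eqref{eq:crit} pays for the curvature, and we do not know whether it is needed.

\begin{conjecture}
A good base exists whenever \eqref{eq:crit} holds with right-hand side $z_v$.
\end{conjecture}

\begin{remark}
There is no such theorem for the common bases of two matroids. Join two vertices by $q$ internally disjoint paths of length three. The resulting bipartite graph has a fractional perfect matching with value $1/q$ on every outer edge. Declare the two outer edges of each path to be a bad pair. Then \eqref{eq:simple} holds for $q\ge16$, but every perfect matching contains a bad pair.
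\end{remark}

\paragraph{Related Work.}
The lopsided LLL~\cite{ES91} covers several symmetric spaces, among them the spanning trees of a complete graph~\cite{LMS13,HV15}. For general matroids, Bansal and Nagarajan~\cite{BN16} obtain additive violation $O(\sqrt d\log n)$, and Bansal~\cite{Ban19} combines the guarantees of iterated and randomized rounding. Additive bounds that hold for all $b_i$ cannot be smaller than order $\sqrt d$, by the usual discrepancy lower bound. Hence they cannot give Corollary~\ref{cor:main}.

The method of~\cite{BMU19} was extended to variables of any rank by Brandt, Grunau and Rozho\v{n}~\cite{BGR20}. Harvey, Srivastava and Vondr\'ak~\cite{HSV18} fix independent variables while keeping Shearer's polynomial positive, and Chen, Chen and Yang~\cite{CCY26} use this invariant in a positional game. In all of these works, the events affected by one step form a clique of a dependency graph that is known in advance.

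Two ingredients of our proof come from elsewhere. Descending along a single concave estimator in a matroid polytope is the principle of pipage rounding, see~\cite{HO14}. Adding a concave correction and then counting bad eigenvalues by a trace bound is a technique from algorithmic discrepancy theory~\cite{BDG16,LRR17,PV23}. In that area, controlling the dangerous rows column by column is central to the work of Bansal and Jiang~\cite{BJ25} and to later work on the Beck--Fiala and Koml\'os problems.

\section{Warm-up: When Bad Events Have Two Elements}\label{sec:warm}
We start with the two dimension counts on which all our proofs rest. The first is a form of the standard uncrossing argument. We use Edmonds' description~\cite{Edm70}
\[
P=\{x\ge0 : x(S)\le r(S)\text{ for all }S\subseteq E,\ x(E)=r(E)\},
\]
where $r$ is the rank function of $M$.

\begin{lemma}\label{lem:face}
Let $x\in P$ and let $U\subseteq E$ satisfy $0<x_v<1$ for all $v\in U$. There is a subspace $Z\subseteq\R^U$ of codimension at most $x(U)$ such that every $\xi\in Z$ extends to a vector $\xi\in\R^E$ with the following property. For all sufficiently small $|\eps|$ we have $x+\eps\xi\in P$, and every inequality of $P$ that is tight at $x$ is tight at $x+\eps\xi$.
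\end{lemma}
\begin{proof}
Call $S$ tight if $x(S)=r(S)$. By submodularity, the tight sets are closed under union and intersection. Take a maximal chain $\emptyset=Y_0\subset\dots\subset Y_k=E$ of tight sets. Every tight set $S$ is a union of differences $Y_j\setminus Y_{j-1}$, since otherwise some $Y_{j-1}\cup(S\cap Y_j)$ would refine the chain.

Remove all elements with $x_v\in\{0,1\}$ from the differences, and call the nonempty remainders \emph{blocks}. The $x$-weight of a block is a positive integer, so at most $x(U)$ blocks are contained in $U$. Let $Z$ be defined by the equations $\xi(D)=0$ for these blocks $D$.

To extend $\xi\in Z$, pick one element outside $U$ in each other block $D$ and choose its entry so that $\xi(D)=0$. Set all remaining entries to $0$. Then $\xi(S)=0$ for all tight $S$, and $\xi_v=0$ whenever $x_v=0$.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $t\in[0,1]^U$. Let $Q\in\R^{U\times U}$ be positive semidefinite, and let $D$ be a nonnegative diagonal matrix with $Q_{uu}\le(1-t_u)D_{uu}$ for all $u$. Then $\tau^\top(Q-D)\tau\le0$ on a subspace of dimension at least $t(U)$.
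\end{lemma}
\begin{proof}
If $D_{uu}=0$, then row and column $u$ of $Q-D$ vanish, so this coordinate contributes a full dimension. We may therefore assume that $D$ is invertible. The matrix $D^{-1/2}QD^{-1/2}$ is positive semidefinite and has trace at most $|U|-t(U)$. So at most $|U|-t(U)$ of its eigenvalues exceed $1$. Apply $D^{-1/2}$ to the span of the other eigenvectors.
\end{proof}

Throughout the paper, let $f(t):=2t-t^2$. On $[0,1]$ this function is increasing and satisfies $f(1)=1$ and $t\le f(t)\le2t$. Since $4(1-t)\le2(2-t)$, it also satisfies
\begin{equation}\label{eq:adm}
t\,f'(t)^2\le-(1-t)\,f(t)f''(t)\qquad(0<t<1).
\end{equation}
With $\beta=(\ln f)'$ and $\alpha=-(\ln f)''=\beta^2-f''/f$, inequality \eqref{eq:adm} reads $\beta^2\le(1-t)\alpha$.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
A \emph{state} consists of $x\in P$, $t\in[0,1]^E$ and a partition of $E$ into \emph{open}, \emph{accepted} and \emph{rejected} elements, denoted by $U$, $T$ and $R$. We require that $t=1$ on $T$, that $x=t=0$ on $R$, that $T$ contains no edge, and that
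\[
s_v:=t_v-f(t_v)\sum_{u\in N(v)}f(t_u)-x_v>0\qquad\text{for all }v\in U.
\]
To obtain a first state, put $t_v=\min\{1,2x_v\}$, reject $v$ if $t_v=0$, and accept $v$ if $t_v=1$. The requirements hold because $\sum_{u\in N(v)}f(t_u)\le4x(N(v))<1/4$.

Take a state with $|U|$ minimum. If $U=\emptyset$, then $x$ is supported on $T$, so $T$ contains a base and we are done. Otherwise, keep the partition and choose $(x,t)$ to minimize
\[
\Phi=\sum_{v\in U}\big(1/s_v+t_v(1-t_v)\big).
\]
The minimum exists because the sublevel sets are compact. An open element with $x_v=0$ could be rejected. An open element with $t_v=1$ could be accepted, since $s_v>0$ shows that it has no neighbor in $T$. Hence $0<x_v<t_v<1$ on $U$.

Define the constants $w_v=s_v^{-2}$ for $v\in U$ and $w_v=0$ otherwise. Let $\tau\in\R^U$, extended by zeros. The second derivative of $-\sum_{v\in U}w_vs_v$ in direction $\tau$ is
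\[
\sum_{uv}(w_u+w_v)f(t_u)f(t_v)\Big[\big(\beta(t_u)\tau_u+\beta(t_v)\tau_v\big)^2-\alpha(t_u)\tau_u^2-\alpha(t_v)\tau_v^2\Big],
\]
where the sum is over the edges that avoid $R$. By \eqref{eq:adm} and Lemma~\ref{lem:trace}, it is nonpositive on a subspace $W$ of dimension at least $t(U)>x(U)$.

For each $\tau$ there is a unique $\xi\in\R^U$ such that no $s_v$ changes to first order along $(x+\eps\xi,t+\eps\tau)$, and $\xi$ depends linearly on $\tau$. So some nonzero $\tau\in W$ has its $\xi$ in the space $Z$ of Lemma~\ref{lem:face}. After extending $\xi$, we can move along this line in both directions. The second derivative of $\Phi$ along it is at most $-2\|\tau\|_2^2<0$, which contradicts minimality.
\end{proof}

\section{Bad Events of Arbitrary Size}\label{sec:main}
We now prove Theorem~\ref{thm:main}, in Sections~\ref{sec:outline} to~\ref{sec:fix}. We work with a more general class of charges, which we use in Section~\ref{sec:cor} to derive Corollary~\ref{cor:main}.

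\subsection{Proof Outline}\label{sec:outline}
The warm-up used the function $f$ mainly through its monotonicity and \eqref{eq:adm}. This suggests the following definition.

\begin{definition}[Charges]
A polynomial $g$ is \emph{admissible} if it is nondecreasing on $[0,1]$, is positive on $(0,1]$, and satisfies \eqref{eq:adm} with $g$ in place of $f$. A \emph{charge} is a finite nonnegative linear combination of functions $t\mapsto\prod_{u\in E}g_u(t_u)$ in which every $g_u$ is admissible.
\end{definition}

Both $f$ and the constant $1$ are admissible. Charges are nonnegative on $[0,1]^E$ and nondecreasing in every coordinate. From now on we fix a charge $C_v$ for every $v\in E$. We also fix an objective $c\cdot x+C_0(t)$, where $c\in\R^E$ and $C_0$ is one more charge.

\begin{definition}
A vector $t\in[0,1]^E$ \emph{represents} $x\in P$ if every $v$ with $x_v>0$ satisfies
\[
x_v<t_v-C_v(t)\qquad\text{or}\qquad C_v(t)<t_v=1.
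\]
A set $T\subseteq E$ is \emph{safe} if every nonempty $S\subseteq T$ has an element $v$ with $C_v(\one_S)<1$.
\end{definition}

Subsets of safe sets are safe. In the applications, the charges are chosen so that safe sets avoid all bad events.

\begin{theorem}\label{thm:round}
If $t$ represents $x$, then some safe base $B$ satisfies $c(B)+C_0(\one_B)\le c\cdot x+C_0(t)$.
\end{theorem}

We prove this by fixing the elements one at a time under the following invariant.

\begin{definition}[Property $P^*$]
Let $x\in P$ and $t\in[0,1]^E$, and let $E=U\cup T\cup R$ be a partition into open, accepted and rejected elements. This state has \emph{property $P^*$} if
\begin{enumerate}
\item $t_v=1$ for $v\in T$, and $x_v=t_v=0$ for $v\in R$,
\item the \emph{slack} $s_v:=t_v-C_v(t)-x_v$ is positive for every $v\in U$, and
\item $T$ is safe.
\end{enumerate}
For a parameter $\Lambda\ge0$, the \emph{potential} of the state is
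\[
\Phi:=\Lambda\big(c\cdot x+C_0(t)\big)+\sum_{v\in U}\Big(\frac1{s_v}+t_v(1-t_v)\Big).
\]
\end{definition}

\begin{lemma}[Element Fixing Lemma]\label{lem:fix}
For every state with property $P^*$ and $U\ne\emptyset$, there is a state with property $P^*$ that has fewer open elements and no larger potential.
\end{lemma}

This lemma is proved in Section~\ref{sec:fix}. We first derive the theorems from it.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Reject every $v$ with $x_v=0$ and set $t_v=0$. This increases no charge. Then accept every $v$ with $t_v=1$. If $v\in S\subseteq T$, then $C_v(\one_S)\le C_v(t)<1$, so $T$ is safe and $P^*$ holds. The potential is at most $\Lambda(c\cdot x+C_0(t))+\Phi_0$, where $\Phi_0$ does not depend on $\Lambda$.

Apply Lemma~\ref{lem:fix} until no element is open, and let $x'$ and $T'$ be the final fractional base and accepted set. Since $x'$ is supported on $T'$, it is an average of bases contained in $T'$. The cheapest of them, $B$, is safe and satisfies
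\[
\Lambda\big(c(B)+C_0(\one_B)\big)\le\Lambda\big(c\cdot x'+C_0(\one_{T'})\big)\le\Lambda\big(c\cdot x+C_0(t)\big)+\Phi_0.
\]
There are finitely many bases, so the theorem follows by letting $\Lambda\to\infty$.
\end{proof}

The process can be carried out efficiently if the initial slacks are not too small.

\begin{lemma}[Proof deferred to the appendix]\label{lem:alg}
Let $t$ represent $x$, and let $c\ge0$ and $\delta>0$. Let $N\ge n$ be an integer, and assume that
\begin{enumerate}
\item[(i)] $t_v-C_v(t)-x_v\ge1/N$ whenever $x_v>0$ and $t_v<1$,
\item[(ii)] every factor $g$ in the charges satisfies $|g^{(j)}(y)|\le Ng(y)/y$ for $0<y\le1$ and $j=1,2,3$,
\item[(iii)] the charges and their first two derivatives can be evaluated exactly in polynomial time.
\end{enumerate}
Then a safe base with $c(B)\le(1+\delta)\,c\cdot x$ can be found deterministically in time polynomial in the input length, $N$ and $1/\delta$.
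\end{lemma}

Note that $f$ satisfies (ii) for every $N\ge2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
\[
C_v(t):=\sum_{A\in\F:\,v\in A}\ \prod_{u\in A}f(t_u).
\]
If $A\in\F$, then $C_v(\one_A)\ge1$ for all $v\in A$. Hence every safe base is good.

Choose $t_v\in[0,1]$ with $f(t_v)=\min\{1,z_v\}$, and consider an element with $x_v>0$. By \eqref{eq:crit} we have $z_v>0$. If $z_v<1$, then $x_v+C_v(t)\le z_v/2=f(t_v)/2<t_v$. If $z_v\ge1$, then $t_v=1$ and $C_v(t)\le\sum_{A\ni v}z^{A\setminus\{v\}}\le1/2$. Thus $t$ represents $x$, and in particular a good base exists.

Suppose that the claimed distribution does not exist. By linear programming duality, there are $c\in\R^E$ and numbers $a_S\ge0$ such that every good base $B$ satisfies
\[
c(B)+\sum_{S\subseteq B}a_S>c\cdot x+\sum_{S\subseteq E}a_Sz^S.
\]
This contradicts Theorem~\ref{thm:round} with $C_0(t)=\sum_Sa_S\prod_{u\in S}f(t_u)$.

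For the algorithm we perturb $z$. Put $\sigma=\gamma/(2n(|\F|+1))$ and $\bar z_v=\min\{1,z_v+\sigma\}$. A product of at most $n$ numbers in $[0,1]$ grows by at most $n\sigma$ if each factor grows by at most $\sigma$. So for $x_v>0$,
\[
\sum_{A\ni v}\bar z^{A\setminus\{v\}}\le\sum_{A\ni v}z^{A\setminus\{v\}}+\frac\gamma2\le\frac12-\frac\gamma2-\frac{x_v}{z_v}.
\]
Let $t_v=1$ if $\bar z_v=1$, and let $t_v=\bar z_v/2$ otherwise. In both cases $f(t_v)\le\bar z_v$. In the first case we get $C_v(t)\le1/2$. In the second case $\bar z_v\ge z_v$, so the slack is at least $\bar z_v\gamma/2\ge\sigma\gamma/2$. Now Lemma~\ref{lem:alg} applies.
\end{proof}

\subsection{Representable Vectors}\label{sec:rep}
The vectors represented by $t$ are bounded by the functions $t_v-C_v(t)$. The next lemma shows that every nonnegative combination of these functions has nonnegative curvature in many directions. It takes the place of the convexity lemma in~\cite{BMU19}. For $\tau\in\R^U$ we write $C'[\tau]$ and $C''[\tau]$ for the first and second derivative of $C(t+\eps\tau)$ at $\eps=0$, where the coordinates outside $U$ stay fixed.

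\begin{lemma}\label{lem:curv}
Let $C$ be a charge and let $t\in[0,1]^E$ satisfy $0<t_u<1$ for all $u\in U$. Then $C''[\tau]\le0$ on a subspace of $\R^U$ of dimension at least $t(U)$.
\end{lemma}
\begin{proof}
Write $C=\sum_jm_j$ with $m_j(t)=a_j\prod_ug_{ju}(t_u)$ and $a_j>0$. If $m_j(t)=0$, then a factor outside $U$ vanishes, so $m_j$ stays zero and can be ignored. For the other terms and for $u\in U$, put
\[
\beta_{ju}=(\ln g_{ju})'(t_u)\qquad\text{and}\qquad\alpha_{ju}=-(\ln g_{ju})''(t_u).
\]
Admissibility gives $\beta_{ju}^2\le(1-t_u)\alpha_{ju}$, and in particular $\alpha_{ju}\ge0$. Differentiating twice yields
\[
C''[\tau]=\sum_jm_j(t)\Big[\Big(\sum_{u\in U}\beta_{ju}\tau_u\Big)^2-\sum_{u\in U}\alpha_{ju}\tau_u^2\Big]=\tau^\top(Q-D)\tau,
\]
where $Q=\sum_jm_j(t)\beta_j\beta_j^\top$ and $D$ is diagonal with $D_{uu}=\sum_jm_j(t)\alpha_{ju}$. The matrix $Q$ is positive semidefinite and $Q_{uu}\le(1-t_u)D_{uu}$. The claim follows from Lemma~\ref{lem:trace}.
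\end{proof}

\begin{lemma}\label{lem:dir}
Consider a state with property $P^*$ in which $U\ne\emptyset$, and in which $x_v>0$ and $t_v<1$ for all $v\in U$. Let $C$ be a charge and let $Z$ be the space from Lemma~\ref{lem:face}. Then there is a nonzero $\tau\in\R^U$ with
\[
C''[\tau]\le0\qquad\text{and}\qquad\xi:=\big(\tau_v-C_v'[\tau]\big)_{v\in U}\in Z.
\]
\end{lemma}
\begin{proof}
Slacks are positive and charges are nonnegative, so $0<x_v<t_v<1$ on $U$. The map $\tau\mapsto\xi$ is linear, so the preimage of $Z$ has codimension at most $x(U)$. The subspace from Lemma~\ref{lem:curv} has dimension at least $t(U)>x(U)$. Hence the two spaces share a nonzero vector.
\end{proof}

\subsection{Proof of the Element Fixing Lemma (Lemma~\ref{lem:fix})}\label{sec:fix}
\begin{proof}
Keep the partition, and consider all pairs $(x,t)$ that satisfy $P^*$ and whose potential is at most the current one. The objective is bounded on $P\times[0,1]^E$, so the slacks of these pairs are bounded away from $0$. The pairs therefore form a compact set, and we may choose one that minimizes $\Phi$. We distinguish three cases.
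\begin{enumerate}
\item \emph{Some $v\in U$ has $x_v=0$.} Reject $v$ and set $t_v=0$. No charge increases, so no other slack decreases. Thus $P^*$ still holds and the potential does not increase.

\item \emph{Some $v\in U$ has $t_v=1$.} Accept $v$. If $v\in S\subseteq T\cup\{v\}$, then $\one_S\le t$, and so $C_v(\one_S)\le C_v(t)<t_v-x_v\le1$. Thus $T\cup\{v\}$ is safe. The potential only loses a positive term.

\item \emph{All $v\in U$ have $x_v>0$ and $t_v<1$.} We show that this is impossible. Treat $w_v=s_v^{-2}$ as constants, and apply Lemma~\ref{lem:dir} to the charge
\[
C=\Lambda C_0+\sum_{v\in U}w_vC_v.
\]
Extend $\tau$ by zeros and extend $\xi$ by Lemma~\ref{lem:face}. Then $(x+\eps\xi,t+\eps\tau)$ satisfies $P^*$ for all small $|\eps|$. Let $\varphi(\eps)$ be its potential. By the definition of $\xi$, each slack has first derivative $0$ and second derivative $-C_v''[\tau]$ at $\eps=0$. So $1/s_v$ has second derivative $w_vC_v''[\tau]$. The term $c\cdot x$ is linear in $\eps$, and we obtain
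\begin{equation}\label{eq:second}
\varphi''(0)=C''[\tau]-2\|\tau\|_2^2<0.
\end{equation}
Hence $\eps=0$ is not a local minimum of $\varphi$, contrary to the choice of $(x,t)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of the Main Corollary}\label{sec:cor}
Part (b) needs an admissible substitute for the exponential function.

\begin{lemma}[Proof deferred to the appendix]\label{lem:g}
For every integer $K\ge4$ there is an explicit admissible polynomial $g$ of degree $K+1$ with $g(0)=1$, with $g(y)\le e^{y/K}$ on $[0,1]$, and with $\ln g(1)\ge(1-3/K)/K$. Its first three derivatives have absolute value at most $K$ on $[0,1]$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume $b_i\le n$. Put $\bar x_v=x_v+1/n$, so that $\bar x(S_i)\le b_i+1\le2b_i$. For each part we give charges and a vector $t$ that represents $x$ with slacks at least $1/n$, and we show that safe bases obey the bound. Existence then follows from Theorem~\ref{thm:round} with $C_0=0$, and the algorithm from Lemma~\ref{lem:alg}. The charges below are built from products and elementary symmetric polynomials, so they and their derivatives can be evaluated in polynomial time.

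\medskip\noindent\emph{Part (a).}
Let $\ell_i$ be the least positive integer $\ell$ with $(8b_i)^{\ell}/\ell!\le1/(4d)$. Define
\[
C_v(t):=f(t_v)\sum_{i:\,v\in S_i}\ \sum_{\substack{A\subseteq S_i\setminus\{v\}\\|A|=\ell_i}}\ \prod_{u\in A}f(t_u),\qquad t_v:=\min\{1,2\bar x_v\}.
\]
We have $\sum_{u\in S_i}f(t_u)\le8b_i$, so each inner sum is at most $(8b_i)^{\ell_i}/\ell_i!$. Hence $C_v(t)\le f(t_v)/4\le t_v/2<1$. If $t_v<1$, the slack is at least $t_v/2-x_v=1/n$.

If $S\subseteq S_i$ has $\ell_i+1$ elements, then $C_v(\one_S)\ge1$ for all $v\in S$. So a safe base has at most $\ell_i$ elements in $S_i$.

To bound $\ell_i$, put $y=\ln(4d)/b_i$ and $\ell=\lceil ab_i\max\{1,y/\ln(2+y)\}\rceil$. For a large absolute constant $a$ we have $\ell/(8eb_i)\ge\sqrt{2+y}$. Therefore
\[
(8b_i)^\ell/\ell!\le(8eb_i/\ell)^\ell\le(2+y)^{-\ell/2}\le1/(4d).
\]
Thus $\ell_i\le\ell$, which is the claimed bound.

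\medskip\noindent\emph{Part (b).}
Take $g$ from Lemma~\ref{lem:g}. Put $\mu_i=(1+1/K)(b_i+1)$ and choose rational numbers $\kappa_i$ with
\[
\frac{e^{-\mu_i/K}}{4d(K+1)}\le\kappa_i\le\frac{e^{-\mu_i/K}}{2d(K+1)}.
\]
Define
\[
C_v(t):=f(t_v)\sum_{i:\,v\in S_i}\kappa_i\prod_{u\in S_i\setminus\{v\}}g(t_u),\qquad t_v:=\min\{1,(1+1/K)\bar x_v\}.
\]
Since $t(S_i)\le\mu_i$, the $i$-th product is at most $e^{\mu_i/K}$. Hence $C_v(t)\le t_v/(K+1)<1$. If $t_v<1$, then $t_v-C_v(t)\ge\bar x_v$, so the slack is at least $1/n$.

Let $B$ be a safe base and suppose that $S=B\cap S_i$ is nonempty. Some $v\in S$ satisfies $1>C_v(\one_S)\ge\kappa_i\,g(1)^{|S|-1}$. Taking logarithms gives
\[
|S|\le1+\frac{\mu_i+K\ln(4d(K+1))}{1-3/K}=\big(1+O(1/K)\big)b_i+O\big(K\log(dK)\big).
\]
It remains to choose $K=\Theta(1/\eps)$.
\end{proof}

\appendix
\section{Deferred Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:alg}]
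Take $C_0=0$ and the initial state from the proof of Theorem~\ref{thm:round}. If $c\cdot x=0$, then every element that is not rejected has cost $0$, and we take $\Lambda=0$. Otherwise we take $\Lambda=n(N+1)/(\delta\,c\cdot x)$. By (i), the initial potential is at most
\[
\Lambda\,c\cdot x+n(N+1)\le H:=n(N+1)(1+1/\delta).
\]
It suffices to reach $U=\emptyset$ without increasing $\Phi$. The greedy algorithm then finds a base in $T$ of cost at most $(1+\delta)\,c\cdot x$. All terms of $\Phi$ are nonnegative, so every open element satisfies $t_v\ge s_v\ge1/H$ and $C_v(t)\le1$ throughout.

\medskip\noindent\emph{Derivative bounds.}
Consider a line $(x+\eps\xi,t+\eps\tau)$ with $\tau$ supported on $U$, with $\|\tau\|_\infty\le2$, and with $\|\xi\|_\infty\le4n^2NH$. We only consider values of $\eps$ for which the point lies in $P\times[0,1]^E$.

For $|\eps|\le1/(4H)$, the open coordinates of $t+\eps\tau$ are at least $1/(2H)$. By (ii), the $j$-th derivative in $\eps$ of any factor $g$ then has absolute value at most $(4NH)^jg$, for $j\le3$. By the product rule, the $j$-th derivative of $C_v$ has absolute value at most $(4nNH)^jC_v$. In particular, $C_v\le e$ for $v\in U$ and $|\eps|\le1/(4nNH)$.

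So the first three derivatives of every slack are polynomially bounded. Hence there is an integer $L$, polynomial in $N$ and $H$, such that for $|\eps|\le1/L$ all slacks are at least $1/(2H)$ and the potential $\varphi(\eps)$ satisfies $|\varphi'''(\eps)|\le L$. The same bounds show that $\varphi''(0)$ is a quadratic form in $(\xi,\tau)$ with polynomially bounded coefficients. The cost term is linear and plays no role here.

\medskip\noindent\emph{One iteration.}
If Case 1 or Case 2 of Section~\ref{sec:fix} applies, we fix the element. These two cases did not use that $\Phi$ is minimal.

Otherwise we compute the blocks of Lemma~\ref{lem:face} and form the charge $C$ of Case 3. By Lemma~\ref{lem:dir}, the quadratic form $C''[\tau]-\|\tau\|_2^2$ takes a negative value on the rational subspace $\{\tau:\xi\in Z\}$. Symmetric Gaussian elimination finds such a $\tau$, and we scale it to $\|\tau\|_\infty=1$. The extended vector $\xi$ then satisfies $\|\xi\|_\infty\le n(1+nNH)$. The equality in \eqref{eq:second} gives $\varphi''(0)\le-1$.

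Round the entries of $\tau$ and $\xi$ to the nearest multiples of $2^{-p}$. Then restore the equation $\xi(D)=0$ in each block $D$ by changing one entry. For a suitable fixed $p=O(\log(NH))$, the norm bounds above hold and we still have $\varphi''(0)\le-1/2$. Reverse the direction if necessary, so that $\varphi'(0)\le0$. By Taylor's theorem, for all feasible $0\le\eps\le1/L$,
\[
\varphi(\eps)\le\varphi(0)-\eps^2/4+L\eps^3/6\le\varphi(0)-\eps^2/12.
\]
We move by the largest $\eps\le1/L$ that keeps the point in $P\times[0,1]^E$. The blocks and this step length can be computed in polynomial time, since submodular function minimization and linear optimization over a polytope with a separation oracle are polynomial~\cite{GLS88}.

\medskip\noindent\emph{Running time.}
There are at most $12L^2H$ steps of length $1/L$. After a shorter step, either an open coordinate of $t$ equals $1$ or a new inequality of $P$ is tight. Tight inequalities stay tight, so in the second case the smallest face of $P$ containing $x$ loses a dimension. Hence there are at most $2n$ short steps.

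Finally, keep a common denominator of $x$ and $t$ that is divisible by $2^pL$. A step of length $1/L$ preserves it. A short step multiplies it by a single integer of the form $2^p|\xi(S)|$ or $2^p|\tau_v|$. So all numbers have polynomial length.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:g}]
Put $a_j=1/(Kj)$ for $1\le j<K$ and $a_K=1-\sum_{j<K}a_j$. Since $\sum_{j\le K}1/j\le K$, we have $a_j\ge1/(Kj)$ for all $j\le K$. Define
\[
g(y):=1+\frac1K\sum_{j=1}^Ka_j\Big(y-\frac{y^{j+1}}{j+1}\Big).
\]
On $[0,1]$ we have $0\le g'(y)=\frac1K\sum_ja_j(1-y^j)\le(1-y^K)/K$. Hence $1\le g(y)\le1+y/K\le e^{y/K}$. Moreover,
\[
-(1-y)g''(y)=\frac{1-y}{K}\sum_{j=1}^Kja_jy^{j-1}\ge\frac{1-y^K}{K^2}\ge y\,g'(y)^2.
\]
Together with $g\ge1$, this shows that $g$ is admissible. The bounds $|g''|\le1$ and $|g'''|\le K$ follow from $\sum_ja_j=1$.

Finally, $\sum_ja_j/(j+1)\le1/K+1/(K+1)\le2/K$. So $\eta:=g(1)-1$ lies between $(1-2/K)/K$ and $1/K$, and $\ln g(1)\ge\eta-\eta^2/2\ge(1-3/K)/K$.
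\end{proof}

\end{document}
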